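\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\numberwithin{equation}{section}

\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\C}{\mathbb C}
\newcommand{\Kb}{\overline K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Zb}{\overline{\mathcal Z}}
\newcommand{\Rb}{\overline R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bk}{\mathbf k}
\newcommand{\bB}{\mathbf B}
\newcommand{\Bb}{\overline{\mathbf B}}
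\newcommand{\TB}{\mathbb T_{\mathbf B}}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fL}{\mathfrak L}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}

\title[Zagier-Hoffman's conjectures in genus one]{Analogues of Zagier-Hoffman's conjectures for elliptic function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be an elliptic curve over $\Fq$ with $h\geq 3$ rational points, a condition which always holds when $q\geq 7$. We consider the multiple zeta values of $E$ in positive characteristic, with all ideal classes taken into account, and we determine all linear relations among them. We obtain an explicit basis in every weight. The dimensions satisfy an explicit Fibonacci-like recurrence which depends only on $q$ and $h$. These are analogues in genus one of the conjectures of Hoffman and Zagier. We also show that these values span a polynomial algebra whose quotient by $\zeta_A(q-1)$ is a cofree Hopf algebra.
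\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Classical multiple zeta values} ${}$\par

Euler's multiple zeta values (MZV's) are the real numbers
\[ \zeta(n_1,\dots,n_r)=\sum_{0<k_1<\dots<k_r}\frac{1}{k_1^{n_1}\cdots k_r^{n_r}},\qquad n_i\geq 1,\ n_r\geq 2, \]
and $n_1+\dots+n_r$ is their weight. Zagier \cite{Zag94} conjectured that the dimensions of their $\mathbb Q$-spans in each weight have generating series $1/(1-X^2-X^3)$. Hoffman \cite{Hof97} proposed as a basis the values with all $n_i\in\{2,3\}$. The upper bound is a theorem of Terasoma \cite{Ter02} and Deligne-Goncharov \cite{DG05}, and Brown \cite{Bro12} proved that Hoffman's family spans. Its linear independence is not known.

\subsection{Multiple zeta values in positive characteristic} ${}$\par

Let $K$ be the function field of a curve over a finite field $\Fq$ of characteristic $p$. Let $\infty$ be a rational point and $A\subset K$ the ring of functions regular outside $\infty$. We write $K_\infty$ for the completion of $K$ at $\infty$, $\C_\infty$ for its completed algebraic closure, and $\Kb\subset\C_\infty$ for the algebraic closure of $K$. Fix a uniformizer $\pi\in K$ at $\infty$. A function is \emph{monic} if its expansion in $\pi$ has leading coefficient $1$. Thakur \cite{Tha04} defined
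\begin{equation}\label{eq: Thakur}
\zeta_A(s_1,\dots,s_r)=\sum\frac{1}{a_1^{s_1}\cdots a_r^{s_r}}\in K_\infty,
\end{equation}
with $a_i\in A$ monic and $\deg a_1>\dots>\deg a_r$.

In genus zero these values are well understood. The analogues of Zagier-Hoffman's conjectures, due to Todd \cite{Tod18} and Thakur, predict an explicit basis and the dimension series $(1-X^q)/(1-X-\dots-X^q)$. Ngo Dac \cite{ND21} proved the algebraic part. The full conjectures were proved by Im, Kim, Le, Ngo Dac and Pham \cite{IKLNDP24} and by Chang, Chen and Mishiba \cite{CCM23}. The shuffle and stuffle Hopf algebras of the theory were constructed in \cite{IKLNDP23}, which is the starting point of the present work. Mishiba constructed a coaction on the values themselves (see Tsui \cite{Tsu26}), and Lai \cite{Lai26} showed that they span a polynomial algebra.

Much less has been published in positive genus. The shuffle relations remain valid \cite{Tha10}, and Matsuzuki \cite{Mat23} proved non-vanishing results. Green and Ngo Dac \cite{GND20} found all algebraic relations among the depth one values of Goss for elliptic curves. Lara Rodr\'iguez and Thakur \cite{LRT20} discovered the first relations in higher depth with non-constant coefficients, which led to the universal Eulerian families of Chung, Ngo Dac and Pellarin \cite{CNDP21}. It is observed in \cite{LRT20} that the binary relations of the genus zero theory do not explain these identities. It is also suggested there that, when the class number exceeds one, one should combine the different ideal classes with coefficients in the Hilbert class field. We have found no closed dimension formula and no basis in the literature, even conjectural, for any curve of positive genus.

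\subsection{Main results} ${}$\par

We give such a formula and such a basis in genus one. From now on $K$ is the function field of an elliptic curve $E$ with origin $\infty$, also written $0$. We put
\[ G=E(\Fq),\qquad h=|G|, \]
and \emph{we assume that $h\geq 3$}. By Hasse's bound this excludes only finitely many curves, all with $q\leq 5$.

\subsubsection{Multiple zeta values of $E$} ${}$\par

We regard a nonzero ideal $I\subset A$ as an effective divisor. Its class is the sum $c\in G$ of its points. Let $\langle I\rangle\in K$ be the monic function with divisor $I-(c)-(\deg I-1)(\infty)$. For a principal ideal this is the monic generator. An \emph{MZV of $E$ of weight $w$} is a sum
\begin{equation}\label{eq: MZV}
\sum\frac{1}{\langle I_1\rangle^{s_1}\cdots\langle I_n\rangle^{s_n}}\in K_\infty,\qquad s_i\geq 1,\quad s_1+\dots+s_n=w.
\end{equation}
Here each $I_i$ runs through a prescribed class, and for each $i<n$ one prescribes either $\deg I_i>\deg I_{i+1}$ or $\deg I_i=\deg I_{i+1}$. Let $\cZ_w$ and $\Zb_w$ be the spans of these values over $K$ and $\Kb$, with $\cZ_0=K$ and $\Zb_0=\Kb$. We put $\Zb=\sum_w\Zb_w$.

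Equalities of degrees appear as soon as one multiplies two sums. In genus zero they can be removed by Thakur's shuffle formula, so the same definition gives back the usual spaces. For $E$, the space $\Zb_w$ contains Thakur's values \eqref{eq: Thakur} of weight $w$. It also contains Goss's zeta value at $w$, which is a sum over all ideals.

\subsubsection{The dimension} ${}$\par

Put
\[ \chi(X)=(1-X)\bigl(1+(h-1)X^{q-1}\bigr)-h\,(X+X^2+\dots+X^{q-1}). \]

\begin{theoremx}[Analogue of Zagier's conjecture]\label{thm: A}
We have $\Zb=\bigoplus_{w\geq0}\Zb_w$, and
\[ \sum_{w\geq 0}\dim_{\Kb}\Zb_w\,X^w=\frac{1-X}{\chi(X)},\qquad
\sum_{w\geq 0}\dim_{K}\cZ_w\,X^w=\frac{(1-X)(1+(h-1)X^{q-1})}{\chi(X)}. \]
\end{theoremx}

Write $d(w)=\dim_{\Kb}\Zb_w$, with $d(w)=0$ for $w<0$. If $q\geq3$, then $d(0)=1$, $d(1)=h$ and, for $w\geq2$,
\[ d(w)=(h+1)\,d(w-1)+h\sum_{i=2}^{q-2}d(w-i)+d(w-q+1)+(h-1)\,d(w-q). \]
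If $q=2$, then $d(0)=d(1)=1$ and $d(w)=2d(w-1)+(h-1)d(w-2)$. For example, $q=3$ and $h=4$ give $1,4,21,112,593,\dots$

\subsubsection{The basis}\label{sec: basis} ${}$\par

For $c\in G$ and $d\geq0$ we consider the power sums
\[ S_d(c;s)=\sum_{I\text{ of class }c,\ \deg I=d}\langle I\rangle^{-s},\qquad x_c(d)=S_d(c;1). \]
A \emph{letter} is a non-constant monomial $a$ in commuting variables $x_c$ $(c\in G)$. Its weight is its degree, and $a(d)$ denotes its value at $(x_c(d))_c$. To a word $\fw=(a_1,\dots,a_r)$, of depth $r$ and weight $w(\fw)=\sum_i \deg a_i$, we attach
\[ Z(\fw)=\sum_{d_1>\dots>d_r\geq0}a_1(d_1)\cdots a_r(d_r),\qquad Z(\emptyset)=1. \]
This is an MZV of $E$ in which all exponents are $1$.

Fix three distinct points $c_1,c_2,c_3\in G$. The following letters are called \emph{reduced}:
\begin{itemize}
\item the monomials in $x_{c_1},x_{c_2},x_{c_3}$ which are not divisible by $x_{c_1}^2x_{c_2}$;
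\item the monomials $x_{c_1}^ix_c^j$ with $i\geq0$, $j\geq1$ and $c\notin\{c_1,c_2,c_3\}$.
\end{itemize}
A reduced letter is \emph{admissible} unless it equals $x_c^s$ for some $c\in G$ and some multiple $s$ of $q-1$. A word is admissible if all its letters are.

\begin{theoremx}[Analogue of Hoffman's conjecture]\label{thm: B}
The values
\[ \zeta_A(q-1)^m\,Z(\fw),\qquad m\geq0,\quad \fw\text{ admissible},\quad m(q-1)+w(\fw)=w, \]
form a $\Kb$-basis of $\Zb_w$. One gets a $K$-basis of $\cZ_w$ by replacing each factor $\zeta_A(q-1)^m$ with $m\geq1$ by the $h$ factors $\zeta_A(q-1)^{m-1}Z(x_c^{q-1})$, $c\in G$.
\end{theoremx}

The proof also gives a complete set of linear relations (see Theorem \ref{thm: relations}).

\subsubsection{Hopf algebra structure} ${}$\par

\begin{theoremx}\label{thm: C}
Put $\cH=\Zb/\zeta_A(q-1)\Zb$.
\begin{enumerate}[$(1)$]
\item The rule $Z(\fw)\mapsto\sum_{(\fu,\fv)=\fw}Z(\fu)\otimes Z(\fv)$ makes $\cH$ a connected graded Hopf algebra and defines a coaction $\Zb\to\Zb\otimes_{\Kb}\cH$.
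\item As a connected graded coalgebra, $\cH$ is cofree. It has $hs$ cogenerators of weight $s$ if $(q-1)\nmid s$, and $h(s-1)$ if $(q-1)\mid s$.
\item $\Zb$ is a polynomial algebra over $\Kb$ with $n_i$ generators of weight $i$, where $\prod_{i\geq1}(1-X^i)^{-n_i}=(1-X)/\chi(X)$. In particular, the MZV's of $E$ of weight at most $w$ generate a field of transcendence degree $n_1+\dots+n_w$ over $K$.
\end{enumerate}
\end{theoremx}

We do not treat the curves with $h\leq2$ or the curves of higher genus. Theorem \ref{thm: B} decides any given linear relation among the values \eqref{eq: Thakur}, but we do not give a closed formula for the dimension of the subspace which they span alone.

\subsubsection{Ingredients of the proofs} ${}$\par

The idea of interpolating power sums by functions on the square of the Hilbert class curve goes back to Thakur \cite{Tha92} and Anderson \cite{And94}. It was made explicit for elliptic curves by Green and Papanikolas \cite{GP18}. In \cite{LRT20} individual identities are proved by solving Frobenius difference equations in such functions, and it is asked when these equations are solvable.

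Our proofs rest on two facts. First, the $h$ power sums $x_c$ form a \emph{complete} linear system of degree $h$ on an elliptic curve, so that the letters of each weight span a full Riemann-Roch space. Second, we determine exactly which elements of these spaces telescope (Theorem \ref{thm: decomposition}). The second fact gives the spanning statement at once. It also gives the linear independence, through deformation series in the style of Anderson-Thakur \cite{AT09} and Chang \cite{Cha14} and the criterion of Anderson, Brownawell and Papanikolas \cite{ABP04}.

\subsection{Organization of the paper} ${}$\par

\begin{itemize}
\item In \S\ref{sec: stuffle} we show that the values $Z(\fw)$ span all MZV's of $E$.
\item In \S\ref{sec: surface} we interpolate the power sums on the surface $E\times E$.
\item In \S\ref{sec: letters} we prove the decomposition theorem for letters.
\item In \S\ref{sec: deformation} we realize letters as entire functions and adapt the criterion of \cite{ABP04}.
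\item In \S\ref{sec: ZH} we prove Theorems \ref{thm: A} and \ref{thm: B}, and in \S\ref{sec: Hopf} we prove Theorem \ref{thm: C}.
\end{itemize}

\section{Stuffle algebra and stuffle map in genus one}\label{sec: stuffle}

This section reduces the sums \eqref{eq: MZV} to the values $Z(\fw)$. In genus zero the corresponding statement compares MZV's with Carlitz multiple polylogarithms (see \cite{IKLNDP24} and \cite[\S3]{IKND26}).

\subsection{The stuffle algebra} ${}$\par

Let $\mathfrak C$ be the $\Fp$-vector space with basis the words of \S\ref{sec: basis}. The stuffle product has unit $\emptyset$ and satisfies
\[ (a,\fu)*(b,\fv)=(a,\fu*(b,\fv))+(b,(a,\fu)*\fv)+(ab,\fu*\fv). \]
With the deconcatenation coproduct $\Delta$, it makes $\mathfrak C$ a connected graded Hopf algebra (see \cite{Hof00} and \cite[\S9]{IKLNDP23}). Let $Z_{<d}(\fw)$ be the part of the series $Z(\fw)$ where all $d_i<d$. Splitting a product of two sums according to the order of the indices shows that $Z_{<d}$ and $Z$ are algebra homomorphisms $\mathfrak C\to K_\infty$.

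\subsection{Power sums} ${}$\par

Put $\Lambda_{c,d}=H^0(E,\cO((c)+(d-2)(\infty)))$. Its monic elements are the $\langle I\rangle$ with $I$ of class $c$ and degree $<d$. The $\langle I\rangle$ of class $c$ and degree $d$, if there are any, form a coset of $\Lambda_{c,d}$ in $\Lambda_{c,d+1}$.

We call $(c,d)$ \emph{regular} if $d\geq2$, or if $d=1$ and $c\neq0$. In this case the coset exists and $\dim\Lambda_{c,d}=d-1$. For the remaining pairs we have
\begin{equation}\label{eq: initial}
x_0(0)=1,\qquad x_0(1)=0,\qquad x_c(0)=0\quad(c\neq0).
\end{equation}
We set
\[ e_{c,d}(X)=X\prod_{0\neq a\in\Lambda_{c,d}}\Bigl(1-\frac Xa\Bigr),\qquad y_c(d)=\sum_{0\leq i<d}x_c(i)^{q-1}. \]
The next lemma is a standard computation going back to Carlitz.

\begin{lemma}\label{lem: power sums}
For all $c\in G$ and $d\geq0$ we have
\begin{gather}
\sum_{s\geq1}S_d(c;s)X^{s-1}=\frac{x_c(d)}{1-x_c(d)e_{c,d}(X)},\qquad e_{c,d+1}=e_{c,d}-x_c(d)^{q-1}e_{c,d}^q,\label{eq: generating}\\
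S_d(c;q-1)=x_c(d)^{q-1},\qquad S_d(c;q^2-1)=x_c(d)^{q^2-q}\,y_c(d+1).\label{eq: special sums}
\end{gather}
Moreover $x_c(d)\neq0$ if $(c,d)$ is regular.
\end{lemma}

\begin{proof}
Write $x=x_c(d)$ and $e=e_{c,d}$. If there is no ideal of class $c$ and degree $d$, there is nothing to prove. Otherwise let $a_0+\Lambda_{c,d}$ be the above coset. The polynomial $e$ is $\Fq$-linear with derivative $1$, so $\sum_{a\in a_0+\Lambda_{c,d}}(a-X)^{-1}=(e(a_0)-e(X))^{-1}$. This gives $x=1/e(a_0)$ and the first formula. The two sides of the second formula have the same degree, the same roots and the same linear term.

It follows that $e\equiv X-y_c(d)X^q\pmod{X^{q^2}}$. Hence $S_d(c;q-1)=x^{q-1}$ and
\[ S_d(c;q^2-1)=\sum_{j=0}^{q-1}\binom{N_j}{j}(-y_c(d))^jx^{N_j+1},\qquad N_j=q^2-2-j(q-1). \]
As $N_j\equiv j-2\pmod q$, the binomial coefficient is $-1$ for $j=1$ and $0$ for $j\geq2$, by Lucas's theorem. The sum is therefore $x^{q^2-q}(x^{q-1}+y_c(d))$.
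\end{proof}

In particular $\zeta_A(q-1)=Z(x_0^{q-1})$. We abbreviate this number to $\zeta$.

\begin{proposition}\label{prop: stuffle map}
The values $Z(\fw)$ with $w(\fw)=w$ span $\cZ_w$. Consequently $\cZ_w\cZ_{w'}\subset\cZ_{w+w'}$.
\end{proposition}

\begin{proof}
Let $\mathcal S_n$ be the $\Fp$-span of the sequences $d\mapsto Z_{<d}(\fw)$ with $w(\fw)=n$. Then $\mathcal S_n\mathcal S_{n'}\subset\mathcal S_{n+n'}$. If $a$ is a letter of weight $s$ and $\varphi\in\mathcal S_n$, then $d\mapsto\sum_{i<d}a(i)\varphi(i)$ lies in $\mathcal S_{n+s}$.

By \eqref{eq: generating} we have $e_{c,d}=X-\sum_{i<d}x_c(i)^{q-1}e_{c,i}^q$. By induction on $n$, the coefficient of $X^{n+1}$ in $e_{c,d}$ lies in $\mathcal S_n$. Hence $S_d(c;s)\in\sum_{j=1}^sx_c(d)^j\mathcal S_{s-j}$. An MZV of weight $w$ has the form $\sum_{d_1>\dots>d_r}P_1(d_1)\cdots P_r(d_r)$, where each $P_i$ is a product of power sums. By induction on $r$, its partial sums form an element of $\mathcal S_w$. We conclude by passing to the limit.
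\end{proof}

\section{Power sums and the surface $E\times E$}\label{sec: surface}

In this section we place the sequences $x_c(d)$ and $y_c(d)$ in a graded difference algebra and compute their divisors.

\subsection{Notation} ${}$\par

Let $F$ be the $q$-Frobenius endomorphism of $E$, and let $\lambda=1-F$. The isogeny $\lambda$ has kernel $G$ and its differential is the identity. Let $\Xi\in E(K)$ be the generic point, so that $a(F^j\Xi)=a^{q^j}$ for $a\in K$. It lies in the formal group of $E$ over $K_\infty$. We put
\[ V=\sum_{j\geq0}F^j\Xi\in E(K_\infty),\qquad V_d=F^dV,\qquad H=\Fq(V). \]
Then $\lambda V=\Xi$, and $H$ is the Hilbert class field of $A$, of degree $h$ over $K$. The image of $V$ under a nonzero endomorphism is never in $G$. This applies to every polynomial in $F$ whose lowest coefficient is $\pm1$.

For a non-constant map $\varphi:E^n\to E$ we write $[\varphi]$ for the divisor $\varphi^*(\infty)$.

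\begin{lemma}\label{lem: cube}
There is a rational function $\mu(P,Q;Y)$ on $E^3$, defined over $\Fq$ and symmetric in $P,Q$, such that
\begin{equation}\label{eq: cube}
\dv\mu=[Y-P]+[Y-Q]+[P+Q]-[Y-P-Q]-[Y]-[P]-[Q]
\end{equation}
and $\pi(Y)\mu|_{Y=0}=1$. Moreover $\pi(P)\mu|_{P=0}$ is a constant $\nu\in\Fq^\times$.
\end{lemma}

\begin{proof}
The divisor is principal by the theorem of the cube. The two restrictions have divisor zero on $E^2$, so they are constant. We normalize the first one to be $1$. This determines $\mu$, whence the symmetry.
\end{proof}

Thus, if $P,Q,P+Q\neq0$, then $\mu(P,Q;\cdot)$ is the monic function with divisor $(P)+(Q)-(P+Q)-(\infty)$. On $E\times E$, with coordinates $(T,U)$, we define
\begin{align*}
f_c&=\mu(\lambda U,\ c+FU-FT;\ \lambda T),\\
g_c&=\mu(U-FT,\ c;\ \lambda T)\quad(c\neq0),\qquad g_0=1,\\
\ell_c&=\mu(F\lambda T,\ c+U-FT;\ \lambda T).
\end{align*}

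\subsection{Product formulas} ${}$\par

Formulas of the following kind appear in \cite{Tha92,GP18}. We prove them in the form that we need.

\begin{proposition}\label{prop: product}
The functions below are regular and nonzero at the indicated points, and
\begin{enumerate}[$(1)$]
\item $x_c(d)=f_c(V,V_d)\,x_c(d+1)$ if $(c,d)$ is regular;
\item $x_c(d)=g_c(V,V_d)\,x_0(d)$ if $d\geq2$;
\item $y_c(d)=x_c(d)^{q-1}f_c(FV,V_d)/\ell_c(V,V_d)$ if $d\geq3$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first assertion is read off from \eqref{eq: cube}. Let $(c,d)$ be regular, and put $W_{c,d}=c+V_d-V_1$. Let $\phi_{c,d}$ be the monic function with divisor
\[ \sum_{j=1}^{d-1}(F^j\Xi)+(W_{c,d})-(c)-(d-1)(\infty). \]
Consider $\psi(Y)=\sum_aa(Y)/a^q$, where $a$ runs through the $\langle I\rangle$ of class $c$ and degree $d$. It is a section of $\cO((c)+(d-1)(\infty))$ over $K$ with leading coefficient $x_c(d)^q\neq0$.

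For $1\leq j\leq d-1$ we have $\psi(F^j\Xi)=(\sum_aa^{q^{j-1}-1})^q=0$. Indeed, $a^{q^{j-1}-1}=\prod_{0\leq i<j-1}(a^{q^i})^{q-1}$ is a polynomial of degree $<(d-1)(q-1)$ in the $d-1$ affine coordinates of $a$, and these run through $\Fq$. The last zero of $\psi$ is determined by the group law, so $\psi=x_c(d)^q\phi_{c,d}$.

Let $\psi^{(1)}$ be obtained by raising the coefficients of $\psi$ to the power $q$. Then $\psi(\Xi)=S_d(c;q-1)$ and $\psi^{(1)}(\Xi)=S_d(c;q^2-1)$. By \eqref{eq: special sums},
\begin{equation}\label{eq: phi}
x_c(d)=1/\phi_{c,d}(\Xi),\qquad y_c(d+1)=x_c(d)^q\,\phi_{c,d}^{(1)}(\Xi).
\end{equation}
Comparing divisors of monic functions gives, with $c\neq0$ in the second formula,
\begin{gather*}
\phi_{c,d+1}/\phi_{c,d}=\mu(F^d\Xi,W_{c,d+1};\cdot),\qquad \phi_{0,d}/\phi_{c,d}=\mu(W_{0,d},c;\cdot),\\
\phi_{c,d}/\phi_{c,d-1}^{(1)}=\mu(F\Xi,W_{c,d};\cdot).
\end{gather*}
We evaluate at $\Xi$ and use \eqref{eq: phi}. This gives (1), (2) and
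\[ y_c(d)=\frac{x_c(d-1)^q}{x_c(d)\,\ell_c(V,V_d)}. \]
Since $x_c(d-1)^q=f_c(FV,V_d)x_c(d)^q$ by (1), we get (3).
\end{proof}

\subsection{The difference algebra} ${}$\par

Let $\mathbb M=\Fq(E\times E)$ and let $\bk\subset\mathbb M$ be the field of functions of $T$. Let $\tau$ be the $\bk$-linear endomorphism of $\mathbb M$ induced by $(T,U)\mapsto(T,FU)$. We extend it to the graded ring
\[ R=\bigoplus_{s\in\mathbb Z}R_s,\qquad R_s=\mathbb M\,x_0^s, \]
by $\tau x_0=x_0/f_0$, and we put $\delta=\tau-1$. We define
\[ x_c=g_cx_0\in R_1,\qquad y_c=x_c^{q-1}f_c(FT,U)/\ell_c\in R_{q-1}. \]
In this way every letter of weight $s$ gives an element of $R_s$.

A function in $\mathbb M$ which vanishes at $(V,V_d)$ for all large $d$ is zero. So Proposition \ref{prop: product} and the definition of $y_c(d)$ imply
\begin{equation}\label{eq: formal}
\tau x_c=x_c/f_c,\qquad \delta y_c=x_c^{q-1}.
\end{equation}

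For a nonzero $b=\varphi x_0^s\in R_s$ we define a divisor on $E\times E$ by
\[ \Div b=\dv\varphi+s\bigl([U-FT]-[U-T]\bigr). \]
We can restrict it to the curve $E_{\bk}$ with coordinate $U$. For $P\in E(\overline\bk)$, let $v_P(b)$ be the multiplicity of $P$ in this restriction.

\begin{lemma}\label{lem: divisors}
For nonzero $b\in R_s$ and $c\in G$ we have
\begin{align}
\Div(\tau b)&=\tau^*\Div b+s\bigl([\lambda T]+[\lambda U]-[\lambda(U-T)]\bigr),\label{eq: Div tau}\\
v_P(\tau b)&=q\,v_{FP}(b)+s\,\mathbf 1_G(P)-s\,\mathbf 1_{T+G}(P),\label{eq: v tau}\\
\Div x_c&=[U-FT+c]-[U-T+c]+[\lambda T-c]-[\lambda T],\label{eq: Div x}\\
v_c(y_0)&=-1.\label{eq: v y}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq: cube},
\begin{multline}\label{eq: div f}
\dv f_0=[\lambda(U-T)]+[FU-T]+[U-FT]\\-[U-T]-[\lambda T]-[\lambda U]-[FU-FT].
\end{multline}
This gives \eqref{eq: Div tau} for $b=x_0$, hence for all $b$. Formula \eqref{eq: v tau} follows because $F$ is purely inseparable of degree $q$ and $\lambda$ is separable. Formula \eqref{eq: Div x} is \eqref{eq: cube} applied to $g_c$. Finally, in the divisors of $f_0(FT,U)$ and $\ell_0$, the only term which does not involve $T$ is the term $-[\lambda U]$ of the first one. This proves \eqref{eq: v y}.
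\end{proof}

\section{Decomposition of the space of letters}\label{sec: letters}

The goal of this section is Theorem \ref{thm: decomposition}, on which both the upper and the lower bound depend. Throughout, $s\geq1$ and dimensions are taken over $\bk$.

\subsection{Riemann-Roch spaces} ${}$\par

For an effective divisor $D'$ on $E_{\bk}$, let $L_s(D')$ be the space of $b\in R_s$ with $\sum_Pv_P(b)(P)\geq-D'$, together with $0$. The divisor $s(FT)-s(T)$ has degree $0$ and is not principal, since $s\lambda T\neq0$. Thus
\begin{equation}\label{eq: RR}
\dim L_s(D')=\deg D',\qquad\text{and in particular } L_s(0)=0.
\end{equation}
Put $D=\sum_{c\in G}(T+c)$ and $D_\infty=\sum_{c\in G}(c)$. We define
\[ \cY_s=L_s(sD),\qquad \cA_s=L_s\Bigl(sD+\Bigl\lfloor\frac{s-1}{q-1}\Bigr\rfloor D_\infty\Bigr),\qquad \cB_s=L_s\Bigl(\Bigl\lfloor\frac{s}{q-1}\Bigr\rfloor D_\infty\Bigr). \]
At a point $c\in G$, the condition is $v_c>-s/(q-1)$ for $\cA_s$ and $v_c\geq-s/(q-1)$ for $\cB_s$. Hence, using \eqref{eq: v tau},
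\begin{equation}\label{eq: products}
\cA_s\cdot\cB_{s'}\subset\cA_{s+s'},\qquad \cA_s\cdot\tau\cB_{s'}\subset\cA_{s+s'}.
\end{equation}
Let $\cW_s\subset R_s$ be the $\bk$-span of the admissible letters of weight $s$.

\begin{proposition}\label{prop: normal}
All letters of weight $s$ lie in $\cY_s$, and the reduced ones form a basis. Thus $\cW_s=\cY_s$ has dimension $hs$ if $(q-1)\nmid s$. If $(q-1)\mid s$, then $\cW_s=L_s((s-1)D)$ has dimension $h(s-1)$.
\end{proposition}

\begin{proof}
By \eqref{eq: Div x}, the divisor of $x_c$ on $E_{\bk}$ is $(FT-c)-(T-c)$. So a monomial has a pole at $T-c$ of order exactly its degree in $x_c$, and it has no poles outside $T+G$.

Put $P_i=T-c_i$ and $D_3=(P_1)+(P_2)+(P_3)$. Then $x_{c_1},x_{c_2},x_{c_3}$ form a basis of $L_1(D_3)$. They embed $E_{\bk}$ as a smooth plane cubic, and $P_1$ maps to $(1:0:0)$. So the equation of the cubic does not contain $x_{c_1}^3$. The function $x_{c_3}/x_{c_1}$ has a simple zero at $P_1$, so the line $x_{c_3}=0$ is not the tangent at $P_1$. Hence the equation contains $x_{c_1}^2x_{c_2}$, which is its leading monomial for the lexicographic order. The $3s$ reduced letters of the first kind are therefore linearly independent elements of $L_s(sD_3)$.

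The $(h-3)s$ letters $x_{c_1}^{s-j}x_c^j$ of the second kind are independent modulo $L_s(sD_3)$, as their poles at the points $T-c$ show. We obtain $hs=\dim\cY_s$ independent elements. Those different from the $h$ pure powers $x_c^s$ lie in $L_s((s-1)D)$, and by \eqref{eq: RR} they form a basis of it.
\end{proof}

\subsection{The decomposition theorem} ${}$\par

\begin{theorem}\label{thm: decomposition}
If $b\in R_s$ and $\delta b\in\cW_s$, then $b=0$. Further,
\[ \cA_s=\cW_s\oplus\delta\cB_s. \]
\end{theorem}

We prove this in four steps. Put $\cK_s=\{b\in R_s:\delta b\in\cY_s\}$.

\subsubsection{Step 1}
We show that $\delta\cB_s\subset\cA_s$. Let $b\in\cB_s$. By \eqref{eq: v tau}, $\delta b$ satisfies the required conditions outside $G$, and $v_c(\delta b)\geq-s/(q-1)$ for $c\in G$. We must check that this inequality is strict when $s=m(q-1)$.

By \eqref{eq: v y} we have $b=\varphi y_0^m$ with $\varphi\in\mathbb M$ regular at $c$. By \eqref{eq: formal},
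\[ \delta b=(\delta\varphi)\,(y_0+x_0^{q-1})^m+\varphi\,\bigl((y_0+x_0^{q-1})^m-y_0^m\bigr). \]
The function $\delta\varphi$ vanishes at $c$ because $Fc=c$, and $v_c(x_0)=0$. So $v_c(\delta b)>-m$.

\subsubsection{Step 2}
\begin{lemma}\label{lem: K}
We have $\cK_s\subset\cB_s$. If $(q-1)\nmid s$, then $\cK_s=0$. If $s=m(q-1)$, then $\dim\cK_s=h$, and each nonzero $b\in\cK_s$ satisfies $v_c(b)=-m$ for some $c\in G$.
\end{lemma}

\begin{proof}
Let $0\neq b\in\cK_s$. Suppose that $b$ has a pole outside $G$. Choose $P\notin G$ such that $v_{FP}(b)=-n<0$ is minimal; note that $F$ permutes $E(\overline\bk)\setminus G$. By \eqref{eq: v tau},
\[ v_P(\tau b)=-qn-s\,\mathbf 1_{T+G}(P)<-n\leq v_P(b). \]
Then $v_P(\delta b)=v_P(\tau b)<-s\,\mathbf 1_{T+G}(P)$, which contradicts $\delta b\in\cY_s$.

If $b$ has a pole at $c\in G$, it must cancel in $\delta b$. So $qv_c(b)+s=v_c(b)$, that is, $v_c(b)=-s/(q-1)$. As $L_s(0)=0$, there is at least one such pole. This proves everything except the value of $\dim\cK_s$ for $s=m(q-1)$, and it shows that $\dim\cK_s\leq h$. By Step 1, $\cK_s$ is the kernel of $\delta:\cB_s\to\cA_s/\cY_s$. Its dimension is thus at least $hm-h(m-1)=h$.
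\end{proof}

In particular $y_c\in\cB_{q-1}$ for all $c$.

\subsubsection{Step 3}
\begin{lemma}\label{lem: residue}
Let $s=m(q-1)$ with $p\nmid s$. If $b\in R_s$ and $\delta b\in\cW_s$, then $b=0$.
\end{lemma}

\begin{proof}
Suppose that $b\neq0$. By Lemma \ref{lem: K}, $b\in\cB_s$. Since $\delta b\in L_s((s-1)D)$, we have $v_{T+c}(\tau b)>-s$. By \eqref{eq: v tau}, this means that $b$ vanishes at $FT+c$ for every $c\in G$. We will contradict the residue theorem by letting $T$ tend to $0$.

Let $c\in G$. At the point $(0,c)$ of $E\times E$ we use the local coordinates $\varepsilon=\pi(T)$ and $z=\pi(U-c)$. Then $\mathbb M\subset\Fq((\varepsilon))((z))$, with $\tau\varepsilon=\varepsilon$ and $\tau z=z^q$. The subring $\cO=\Fq[[\varepsilon]][[z/\varepsilon]]$ is stable under $\tau$ and contains the local ring of the surface. Write $\ord$ for the $\varepsilon$-adic valuation.

Choose $\eta_c\in R_1$ such that $\Div\eta_c$ does not pass through $(0,c)$. By \eqref{eq: Div tau}, $\tau\eta_c/\eta_c$ is a local unit times $\varepsilon z/(z-\varepsilon)$. Hence it lies in $z\cO^\times$. Write
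\[ b=z^{-m}\beta_c\,\eta_c^s,\qquad \beta_c\in\Fq((\varepsilon))[[z]], \]
and let $\kappa_c\in\Fq((\varepsilon))$ be the constant term of $\beta_c$. As $s-qm=-m$, we have $\tau b=z^{-m}u\,\tau(\beta_c)\,\eta_c^s$ for some $u\in\cO^\times$. Since $\delta b$ has no pole at $c$, we get $\beta_c\equiv u\,\tau(\beta_c)\pmod{z^m}$. Iterating this congruence yields
\begin{equation}\label{eq: beta}
\beta_c\equiv\kappa_cu_c\pmod{z^m}\qquad\text{with }u_c\in\cO^\times.
\end{equation}

By Lemma \ref{lem: K} the $\kappa_c$ are not all zero. Fix $c$ with $\ord\kappa_c$ minimal. By the group law there is $b'\in R_{-s}$ whose divisor on $E_{\bk}$ is
\[ (c+FT+s\lambda T)-(c+FT). \]
We multiply $b'$ by a power of $\varepsilon$ so that the curve $T=0$ does not occur in $\Div b'$. Then $b'\eta_{c'}^s$ is a local unit at $(0,c')$ for $c'\neq c$. At $(0,c)$, the function $b'\eta_c^s$ is a local unit times
\[ \frac{z-\pi(FT+s\lambda T)}{z-\varepsilon^q}\ \in\ \frac{\varepsilon}{z-\varepsilon^q}\,\cO^\times. \]
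Here we used $\pi(FT+s\lambda T)\equiv s\varepsilon\pmod{\varepsilon^2}$ and $p\nmid s$.

Multiply the function $bb'\in\mathbb M$ by a nonzero invariant differential in $U$ defined over $\Fq$. The resulting differential on $E_{\bk}$ has poles only in $G$, because $b$ vanishes at $c+FT$. By \eqref{eq: beta}, its residue at $c'\neq c$ is the coefficient of $z^{m-1}$ in an element of $\kappa_{c'}\cO$. So it has order at least $\ord\kappa_c+1-m$. The residue at $c$ is the coefficient of $z^{m-1}$ in $\kappa_c\varepsilon u/(z-\varepsilon^q)$ for some unit $u=\sum_ju_j(z/\varepsilon)^j$ of $\cO$. It equals
\[ -\kappa_c\sum_{j=0}^{m-1}u_j\,\varepsilon^{1-qm+(q-1)j}, \]
which has order exactly $\ord\kappa_c+1-qm$. As $1-qm<1-m$, the sum of the residues is not zero. This is the desired contradiction.
\end{proof}

\subsubsection{Step 4}
If $(q-1)\nmid s$, the first assertion of Theorem \ref{thm: decomposition} is contained in Lemma \ref{lem: K}. If $(q-1)\mid s$, it says that the map
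\[ \delta:\cK_s\to\cY_s/\cW_s \]
is injective. Both spaces have dimension $h$, so this holds if and only if $x_c^s\in\delta\cK_s+\cW_s$ for all $c$. The latter condition passes from $s$ to $ps$ on raising to the power $p$. It holds for $p\nmid s$ by Lemma \ref{lem: residue}. Hence it holds for all multiples $s$ of $q-1$.

By Step 1, $\cW_s\oplus\delta\cB_s$ is now a subspace of $\cA_s$ of dimension $\dim\cW_s+\dim\cB_s$. This equals $\dim\cA_s$ by \eqref{eq: RR} and Proposition \ref{prop: normal}. Theorem \ref{thm: decomposition} follows. \qed

\section{Deformation of the power sums}\label{sec: deformation}

We now specialize $U$ to $V$ and keep $T$ as a variable. The elements of $\cA_s$ and $\cB_s$ become analytic functions of $T$, whose twists give back the power sums at $T=V$.

\subsection{The Anderson-Brownawell-Papanikolas criterion on $E$} ${}$\par

Choose $\theta\in A$ of degree $2$ and put $t=\theta(\lambda T)$, so that $t(V+c)=\theta$ for $c\in G$. Let $\bB\subset\bk$ be the ring of functions regular outside $G$. It is free of rank $2h$ over $\Fq[t]$, and $\bk/\Fq(t)$ is separable. Put $\Bb=\Kb\otimes_{\Fq}\bB$, and let $\fm\subset\Bb$ be the ideal of the point $V$.

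Let $\mathbb T\subset\C_\infty[[t]]$ be the Tate algebra and $\mathbb E\subset\mathbb T$ the ring of entire series. The ring $\TB=\mathbb T\otimes_{\Fq[t]}\bB$ is the completion of $\C_\infty\otimes_{\Fq}\bB$ for the Gauss norm $\|\cdot\|$. This norm is multiplicative because $\overline{\mathbb F}_q\otimes\bB$ is a domain. Let $\mathbb L$ be the fraction field of $\TB$. We denote by $\tau$ the continuous $\bk$-linear automorphism of $\mathbb L$ which is the $q$-th power on $\C_\infty$, and we put $\sigma=\tau^{-1}$.

Nonzero elements of $\bB$ do not vanish at $V$. So evaluation at $T=V$ is defined on the ring $\cE=\mathbb E\otimes_{\Fq[t]}\bk\subset\mathbb L$. Looking at coefficients, one sees that
\begin{equation}\label{eq: limit}
\lim_{d\to\infty}(\tau^d\varphi)(V)=0\qquad\text{if }\varphi\in\cE\text{ and }\|\varphi\|<1.
\end{equation}

\begin{theorem}[{\cite[Theorem 3.1.1 and Proposition 3.1.3]{ABP04}}]\label{thm: ABP}
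Let $\Phi$ be a square matrix over $\Kb[t]$ whose determinant is a nonzero constant times a power of $t-\theta$. Let $\psi$ be a column vector over $\mathbb T$ with $\sigma\psi=\Phi\psi$. Then $\psi$ has entries in $\mathbb E$. For every row vector $\rho$ over $\Kb$ with $\rho\psi(\theta)=0$, there is a row vector $P$ over $\Kb[t]$ with $P(\theta)=\rho$ and $P\psi=0$.
\end{theorem}

\begin{proposition}\label{prop: criterion}
Let $M\subset\TB$ be a finitely generated $\Bb$-submodule such that $(t-\theta)^nM\subset\sigma M\subset M$ for some $n$. Then $M\subset\cE$, and evaluation at $V$ is injective on $M/\fm M$.
\end{proposition}

\begin{proof}
Call a finite free $\Kb[t]$-module with a semilinear action of $\sigma$ \emph{good} if the matrix of $\sigma$ has determinant as in Theorem \ref{thm: ABP}. The module $M$ is good. Since determinants multiply in exact sequences, saturated $\sigma$-stable submodules of a good module, and the quotients by them, are good.

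Fix a basis of $\bB$ over $\Fq[t]$. Let $N\subset\mathbb T$ be the $\Kb[t]$-module generated by all coordinates of all elements of $M$. It is a torsion-free quotient of $M^{2h}$, hence good. Theorem \ref{thm: ABP}, applied to a basis of $N$, shows that $N\subset\mathbb E$ and that evaluation at $\theta$ is injective on $N/(t-\theta)N$.

The module $N'=N\otimes_{\Fq[t]}\bB\simeq N^{2h}$ is good and contains $M$. Let $M'$ be the $\Kb[t]$-saturation of $M$ in $N'$, and let $C$ express a basis of $M$ in a basis of $M'$. The matrices $\Phi,\Phi'$ of $\sigma$ on $M,M'$ satisfy $\sigma(C)\Phi'=\Phi C$. Hence $\sigma(\det C)/\det C$ is a constant times a power of $t-\theta$, and the exponent is $0$ for degree reasons. So $\det C$ is a constant multiple of a polynomial over $\Fq$, and it does not vanish at $\theta$.

It follows that $M/(t-\theta)M\to N'/(t-\theta)N'$ is injective. These are modules over $\Bb/(t-\theta)$, which is a product of copies of $\Kb$ by separability. The factor corresponding to $V$ gives an injection $M/\fm M\to N'/\fm N'=N/(t-\theta)N$, compatible with evaluation.
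\end{proof}

\subsection{The function $\Omega$} ${}$\par

The substitution $U=V$ identifies $\mathbb M$ with $H(E)\subset\Kb(E)\subset\mathbb L$, compatibly with $\tau$. Put $z=\pi(U)=\pi(V)$, so that $|z|<1$. Then $\bB[[z]]\subset\TB$, and the norm of a nonzero series is $|z|^{n}$, where $n$ is its order in $z$. This inclusion agrees with the previous one on $\bB\otimes\cO_{E,\infty}$, whose fraction field is $\mathbb M$.

By \eqref{eq: div f}, the function $zf_0$ is a unit along $(E\setminus G)\times\{0\}$. Its restriction to this curve is $\nu$, by Lemma \ref{lem: cube}. So $zf_0/\nu\in1+z\bB[[z]]$. We choose a $(q-1)$-th root of $z/\nu$ and put
\[ \Omega=(z/\nu)^{1/(q-1)}\prod_{j\geq0}\tau^j(zf_0/\nu)\in\TB^\times. \]
Then $\tau\Omega=\Omega/f_0$.

Put $\Rb_s=\Kb(E)x_0^s$ and $\Rb=\bigoplus_s\Rb_s$. The map $\tau$ extends to an automorphism of $\Rb$, and $x_0\mapsto\Omega$ defines a $\tau$-equivariant homomorphism $\Rb\to\mathbb L$. We use it to regard each $\Rb_s$ as a subspace of $\mathbb L$. By construction,
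\begin{equation}\label{eq: norm}
\|b\|=|z|^{v_0(b)+s/(q-1)}\qquad(0\neq b\in R_s).
\end{equation}

For $0\neq b=\varphi x_0^s\in\Rb_s$, let $\dv_Tb$ be the restriction to $E\setminus G$ of the divisor $\dv\varphi+sq(F^{-1}V)-s(V)$. If $b\in R_s$, this is the restriction of $\Div b$ to $(E\setminus G)\times\{V\}$. Put $D_V=\sum_{c\in G}(V+c)$. By \eqref{eq: Div tau},
\begin{equation}\label{eq: divT}
\dv_T(\tau b)=(\dv_Tb)^{(1)}-sD_V,
\end{equation}
where the twist replaces each point $P$ by $FP$. For $s\geq0$ we define the invertible $\Bb$-module
\[ \cM_s=\{b\in\Rb_s:\dv_Tb\geq-sD_V\}\cup\{0\}. \]

\begin{lemma}\label{lem: M}
For $s\geq0$ the following hold.
\begin{enumerate}[$(1)$]
\item $\cM_s\subset\TB\cap\cE$ and $(t-\theta)^s\cM_s\subset\sigma\cM_s\subset\cM_s$.
\item $\Omega^s$ generates $\cM_s/\fm\cM_s$, and $\omega:=\Omega(V)$ is nonzero.
\item If $s\geq1$, the letters of weight $s$ lie in $\cM_s$. Moreover $\cA_s\subset\bk\cdot\cM_s$ and $\cB_s\subset\bk\cdot\fm\cM_s$.
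\end{enumerate}
\end{lemma}

\begin{proof}
If $\varphi\Omega^s\in\cM_s$, the poles of $\varphi$ outside $G$ lie above $t=\theta$ or $t=\theta^{1/q}$. Since $t-\theta$ and $t-\theta^{1/q}$ are units of $\mathbb T$, we get $\cM_s\subset\TB$. By \eqref{eq: divT}, $\sigma\cM_s$ is defined by the condition $\dv_Tb\geq0$. The multiplicity of $V$ in $\dv_T\Omega^s$ is $-s$. Now (1) and (2) follow from Proposition \ref{prop: criterion}.

By \eqref{eq: Div x} we have $x_c\in\cM_1$, which gives the assertion on letters. Let $b\in\cA_s$. The negative part of $\Div b+s[\lambda(U-T)]$ consists of curves $U=c$ with $c\in G$ and of fibres over closed points of the first factor. Multiplying $b$ by a suitable nonzero element of $\bB$ removes the fibres outside $G$, and the product lies in $\cM_s$. For $b\in\cB_s$ the same argument, applied to $\Div b$, gives a multiple with $\dv_T\geq0$. Such an element lies in $\fm\cM_s$.
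\end{proof}

\subsection{Values at $V$} ${}$\par

For $b\in\cA_s+\cB_s$ and $d\geq0$ we may now define
\[ b(d)=\omega^{-s}\,(\tau^db)(V). \]
This is multiplicative in $b$, and it is linear with respect to the isomorphism $\bk\simeq H$ given by $\gamma\mapsto\gamma(V)$. The next proposition shows that the notation agrees with that of \S\ref{sec: basis}, including in degrees $0$ and $1$.

\begin{proposition}\label{prop: values}
\begin{enumerate}[$(1)$]
\item For all $c\in G$ and $d\geq0$ we have $(\tau^dx_c)(V)=\omega\,S_d(c;1)$.
\item If $a\in\cA_s$, then $a(d)\to0$ as $d\to\infty$.
\item If $b\in\cB_s$, then $b(0)=0$ and $b(\infty)=\lim_db(d)$ exists. It is $0$ if $(q-1)\nmid s$. If $s=m(q-1)$, it is $\gamma(V)\zeta^m$, where $\gamma\in\bk$ is the value of $b/y_0^m$ at $U=0$.
\item We have $\zeta\in H^\times\omega^{1-q}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Put $\omega_{c,d}=(\tau^dx_c)(V)$. In $\cE$ we have
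\[ \tau^dx_c=f_c(T,V_d)\,\tau^{d+1}x_c=g_c(T,V_d)\,\tau^dx_0. \]
By Proposition \ref{prop: product}, there is a constant $\omega'$ with $\omega_{c,d}=\omega'S_d(c;1)$ for all regular pairs. Let $c\neq0$, so that $\omega_{c,1}=\omega'$. By \eqref{eq: cube}, at $T=V$ the function $f_c(T,V)$ has a zero and $g_c(T,V_1)$ has a pole. Hence $\omega_{c,0}=\omega_{0,1}=0$.

It remains to evaluate $x_0=(f_c/g_c)\,\tau x_c$. At $T=U=V$, the arguments of $\mu$ in both $f_c$ and $g_c$ become $(\Xi,c;\Xi)$. At this point $\mu(P,Q;Y)/\pi(Y-P)$ is regular and nonzero. The difference $Y-P$ is $\lambda(T-U)$ for $f_c$ and $T-U$ for $g_c$. Since $\lambda$ has differential $1$, the function $(f_c/g_c)(T,V)$ takes the value $1$ at $T=V$. So $\omega=\omega_{0,0}=\omega'$, and (1) follows from \eqref{eq: initial}.

(2) This follows from \eqref{eq: norm} and \eqref{eq: limit}.

(3) Lemma \ref{lem: M} gives $b(0)=0$. In particular $y_0(d)=\sum_{i<d}x_0(i)^{q-1}$ also in the new notation, and $y_0(\infty)=\zeta$. Now apply \eqref{eq: norm} and \eqref{eq: limit} to $b$ in the first case, and to $b-\gamma y_0^m$ in the second.

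(4) We have $\Omega^{q-1}\in(z/\nu)(1+z\bB[[z]])$, and $y_0/x_0^{q-1}$ has a simple pole along $U=0$. So $\|y_0-\gamma\|<1$ for some $\gamma\in\bk^\times$. By \eqref{eq: limit}, $\omega^{q-1}\zeta=\gamma(V)$.
\end{proof}

\section{Zagier-Hoffman's conjectures in genus one}\label{sec: ZH}

We first prove that the family of Theorem \ref{thm: B} is independent, and then that it spans.

\subsection{Transcendental part} ${}$\par

Letters have norm $<1$. So for every word $\fw=(a_1,\dots,a_r)$ the series
\[ \fL(\fw)=\sum_{d_1>\dots>d_r\geq0}\tau^{d_1}(a_1)\cdots\tau^{d_r}(a_r) \]
converges in $\TB$; we put $\fL(\emptyset)=1$. Separating the terms with $d_r=0$ gives
\begin{equation}\label{eq: functional}
\sigma\fL(\fu,a)=\fL(\fu,a)+\sigma(a)\,\fL(\fu).
\end{equation}

\begin{lemma}\label{lem: descent}
The elements of $\Rb$ fixed by $\tau$ are those of $\bk$. For $s\geq1$ we have $\cW_s\cap\delta\Rb_s=0$.
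\end{lemma}

\begin{proof}
Taking degrees in \eqref{eq: divT} shows that $\delta$ is injective on $\Rb_s$ for $s\neq0$. The fixed field of $\tau$ in $\Kb(E)$ is $\bk$.

Let $b\in\Rb_s$ with $a=\delta b\in\cW_s$. The group $\operatorname{Aut}(\Kb/H)$ acts on $\Rb$, fixing $R$ and commuting with $\tau$. By the injectivity of $\delta$ it fixes $b$. So $b$ is defined over a finite purely inseparable extension of $H$, and $\tau^nb\in R_s$ for large $n$. Then $b=\tau^nb-\sum_{0\leq i<n}\tau^ia$ lies in $R_s$, and $b=0$ by Theorem \ref{thm: decomposition}.
\end{proof}

The principle of the next proof, that nested sums are independent unless a summand telescopes, is familiar from summation theory \cite{Kar81,Sch08}.

\begin{proposition}\label{prop: functions}
The functions $\Omega^s\fL(\fw)$, with $s\geq0$ and $\fw$ admissible, are linearly independent over $\Kb(E)$.
\end{proposition}

\begin{proof}
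Let $\mathcal P$ be the free $\Rb$-module on symbols $[\fw]$ indexed by the admissible words. Let $\sigma$ act on it semilinearly by $\sigma[\emptyset]=[\emptyset]$ and $\sigma[\fu,a]=[\fu,a]+\sigma(a)[\fu]$. By \eqref{eq: functional}, the map $\mathcal P\to\mathbb L$ with $[\fw]\mapsto\fL(\fw)$ commutes with $\sigma$.

Suppose that its kernel contains a nonzero element of the $\Kb(E)$-span of the $x_0^s[\fw]$ with $s\geq0$ and $s+w(\fw)\leq n$. Order this finite basis by increasing depth. Then $\sigma$ preserves the associated flag. The first member of the flag which meets the kernel does so in a $\sigma$-stable line. Take the generator of this line whose leading term is $x_0^s[\fw]$, and divide it by $x_0^s$. We obtain a $\sigma$-fixed element $\sum_\fv b_\fv[\fv]$ of the kernel, with $b_\fv\in\Rb$. The word $\fw$ has maximal depth $r$ in it, and $b_\fw\neq0$.

For $\fv$ of depth $r$, the coefficient $b_\fv$ is fixed by $\sigma$, so it lies in $\bk$. If $r=0$, a nonzero element of $\bk$ maps to zero, which is absurd. Otherwise write $\fw=(\fu,a_0)$. The coefficient of $[\fu]$ gives $\sigma b_\fu+\sum_ab_{(\fu,a)}\sigma a=b_\fu$, that is,
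\[ \sum_ab_{(\fu,a)}\,a=\delta b_\fu. \]
The component of weight $s_0=\deg a_0$ is a nonzero element of $\cW_{s_0}\cap\delta\Rb_{s_0}$. This contradicts Lemma \ref{lem: descent}.
\end{proof}

\begin{theorem}\label{thm: independence}
The numbers $\omega^jZ(\fw)$, with $j\in\mathbb Z$ and $\fw$ admissible, are linearly independent over $\Kb$. In particular, so are the numbers $\zeta^mZ(\fw)$ with $m\geq0$.
\end{theorem}

\begin{proof}
Fix $n$ and let $M=\sum\cM_s\fL(\fw)\subset\TB$, where $s\geq0$, $\fw$ is admissible and $s+w(\fw)\leq n$. The sum is direct by Proposition \ref{prop: functions}. By \eqref{eq: functional} and Lemma \ref{lem: M}, $\sigma$ preserves $M$ and its filtration by depth. On the graded pieces it acts as on the modules $\cM_s$. Thus Proposition \ref{prop: criterion} applies to $M$. So the $\fL(\fw)$ lie in $\cE$, and the numbers $\omega^s\fL(\fw)(V)$ are linearly independent over $\Kb$.

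Splitting the series $\fL(\fw)$ according to which indices are $\geq d$, and using Proposition \ref{prop: values}(1), we get
\[ \fL(\fw)(V)=\sum_{(\fu,\fv)=\fw}(\tau^d\fL(\fu))(V)\cdot\omega^{w(\fv)}Z_{<d}(\fv). \]
Let $d\to\infty$. By \eqref{eq: limit} only the term $\fu=\emptyset$ survives, so $\fL(\fw)(V)=\omega^{w(\fw)}Z(\fw)$. Since $n$ is arbitrary and a relation may be multiplied by any power of $\omega$, the first assertion follows. The second one follows from Proposition \ref{prop: values}(4).
\end{proof}

\subsection{Algebraic part}\label{sec: algebraic} ${}$\par

Put $\cA=\bigoplus_{s\geq1}\cA_s$ and
\[ \mathfrak D=\Kb[\zeta]\otimes_{\bk}\bigoplus_{r\geq0}\cA^{\otimes r}, \]
where $\bk$ maps to $H\subset\Kb$ by evaluation at $V$, and $\zeta$ has weight $q-1$. We write pure tensors of homogeneous elements as words. By Proposition \ref{prop: values}, the series defining $Z$ converges for these words. It gives a $\Kb[\zeta]$-linear map $Z:\mathfrak D\to\C_\infty$ which agrees with the previous one on words in letters.

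Let $b\in\cB_s$. For a word $\fu$, let $\fu^b$ be the word obtained by multiplying its last entry by $b$; for $\fu=\emptyset$, let $\fu^b=b(\infty)\,\emptyset$. For a word $\fv$, let ${}^b\fv$ be the word obtained by multiplying its first entry by $\tau b$; for $\fv=\emptyset$, let ${}^b\fv=0$. By \eqref{eq: products}, Theorem \ref{thm: decomposition} and Proposition \ref{prop: values}(3),
\[ \rho(\fu,b,\fv)=(\fu,\delta b,\fv)-(\fu^b,\fv)+(\fu,{}^b\fv) \]
is a homogeneous element of $\mathfrak D$. Let $J$ be the $\Kb[\zeta]$-span of all these elements.

\begin{theorem}\label{thm: relations}
The kernel of $Z:\mathfrak D\to\C_\infty$ is $J$ and its image is $\Zb$. The admissible words form a basis of $\mathfrak D/J$ over $\Kb[\zeta]$.
\end{theorem}

\begin{proof}
For $d'>d''$ we have
\[ \sum_{d'>d>d''}(\delta b)(d)=b(d')-b(d''+1). \]
This also holds for $d'=\infty$, and for $d''=-1$, where $b(0)=0$. Summing first over the index attached to $\delta b$ gives $Z(\rho(\fu,b,\fv))=0$.

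By Theorem \ref{thm: decomposition}, a word of depth $r$ is a combination of admissible words and of words $(\fu,\delta b,\fv)$ of depth $r$. Modulo $J$, the latter are combinations of words of depth $r-1$. By induction, the admissible words span $\mathfrak D/J$ over $\Kb[\zeta]$. Their images under $Z$ are independent over $\Kb[\zeta]$ by Theorem \ref{thm: independence}, so $\ker Z=J$. The image is contained in $\Zb$, and it equals $\Zb$ by Proposition \ref{prop: stuffle map}.
\end{proof}

\subsection{Proof of Theorems \ref{thm: A} and \ref{thm: B}} ${}$\par

\subsubsection{Coefficients in $\Kb$}
The submodule $J$ is homogeneous. So Theorem \ref{thm: relations} and Proposition \ref{prop: stuffle map} show that $\Zb=\bigoplus_w\Zb_w$ and give the first basis of Theorem \ref{thm: B}. By Proposition \ref{prop: normal}, the admissible letters are counted by
\[ N(X)=\frac{hX}{(1-X)^2}-\frac{hX^{q-1}}{1-X^{q-1}}. \]
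Hence the dimension series is $(1-X^{q-1})^{-1}(1-N(X))^{-1}$. The identity
\[ (1-X)(1-X^{q-1})(1-N(X))=\chi(X) \]
gives the first formula of Theorem \ref{thm: A}.

\subsubsection{Coefficients in $K$}
Let $c\in G$ act on $E\times E$ by $(T,U)\mapsto(T+c,U+c)$. This action commutes with $\tau$ and fixes all the functions $f_{c'}$, $f_{c'}(FT,U)$, $g_{c'}$, $\ell_{c'}$. We extend it to $R$ by fixing $x_0$. It then fixes all letters and all $y_{c'}$, and it preserves $\cA_s$ and $\cB_s$. Evaluation at $V$ identifies $\bk^G=\Fq(\lambda T)$ with $K$.

By Theorem \ref{thm: decomposition} we have $\cA_s^G=\cW_s^G\oplus\delta\cB_s^G$, and $\cW_s^G$ is the $\bk^G$-span of the admissible letters. So the reduction in the proof of Theorem \ref{thm: relations} can be carried out with $G$-invariant entries. Coefficients outside $K$ then arise only from the scalars $b(\infty)\in H\zeta^m$ with $m\geq1$. Therefore
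\begin{equation}\label{eq: over K}
\cZ_w\subset\bigoplus_{w(\fw)=w}K\,Z(\fw)\ \oplus\bigoplus_{\substack{m\geq1\\ m(q-1)+w(\fw)=w}}H\,\zeta^mZ(\fw),
\end{equation}
where $\fw$ is admissible.

We claim that the $h$ numbers $Z(x_c^{q-1})=y_c(\infty)$ form a $K$-basis of $H\zeta$. Let $b=\sum_c\gamma_cy_c$ with $\gamma_c\in\bk^G$ and $b(\infty)=0$. By Proposition \ref{prop: values}(3), $b$ has no pole at $0$. Being $G$-invariant, it has no pole in $G$, so $b\in L_{q-1}(0)=0$. Then $\sum_c\gamma_cx_c^{q-1}=\delta b=0$, and all $\gamma_c$ vanish by Proposition \ref{prop: normal}. This proves the claim.

By the claim and Proposition \ref{prop: stuffle map}, the inclusion \eqref{eq: over K} is an equality. This gives the second basis of Theorem \ref{thm: B}. The corresponding series is
\[ \Bigl(1+\frac{hX^{q-1}}{1-X^{q-1}}\Bigr)\frac1{1-N(X)}=\frac{(1-X)(1+(h-1)X^{q-1})}{\chi(X)}. \]
Theorems \ref{thm: A} and \ref{thm: B} are proved. \qed

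\section{Hopf algebra structure}\label{sec: Hopf}

In this last section we deduce Theorem \ref{thm: C}. For its counterparts in genus zero, see \cite{Lai26,Tsu26}.

\subsection{The coproduct} ${}$\par

Consider the $\Kb$-linear map
\[ \mathfrak D\to\Zb\otimes_{\Kb}\cH,\qquad \zeta^m\fw\mapsto\sum_{(\fu,\fv)=\fw}\zeta^mZ(\fu)\otimes Z(\fv). \]
Let $\rho_0$ be defined like $\rho$, with $b(\infty)$ replaced by $0$. Then $Z(\rho_0(\fu,b,\fv))\in\zeta\Zb$. Listing the cuts of the three words in $\rho$, and keeping scalars in the left factor, we find
\[ \Delta\rho(\fu,b,\fv)=\sum_{(\fu',\fu'')=\fu}\fu'\otimes\rho_0(\fu'',b,\fv)+\sum_{(\fv',\fv'')=\fv}\rho(\fu,b,\fv')\otimes\fv''. \]
So our map kills $J$. By Theorem \ref{thm: relations} it induces maps $\Zb\to\Zb\otimes\cH$ and $\cH\to\cH\otimes\cH$.

Both maps come from the coproduct of $\mathfrak C$ through the surjective algebra homomorphism $Z:\Kb\otimes\mathfrak C\to\Zb$. Hence they are multiplicative, coassociative and counital. Thus $\cH$ is a connected graded bialgebra, and so a Hopf algebra, which coacts on $\Zb$.

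The admissible words form a basis of $\cH$ and are stable under deconcatenation. So $\cH$ is the tensor coalgebra on the admissible letters. With Proposition \ref{prop: normal}, this proves Parts (1) and (2).

\subsection{Algebra structure} ${}$\par

\begin{lemma}
The algebra $\cH$ is reduced.
\end{lemma}

\begin{proof}
Otherwise there is a nonzero homogeneous $\varphi\in\cH$ with $\varphi^p=0$. Take one of minimal weight $s$. As $\Kb$ is perfect, the $p$-th power preserves linear independence in weights $<s$. So $\Delta(\varphi)^p=0$ forces $\varphi$ to be primitive. By Part (2), $\varphi$ is the class of $\xi=\sum_i\gamma_iZ(a_i)$, where the $a_i$ are admissible letters of weight $s$ and $\gamma_i\in\Kb$.

We have $\xi^p=\sum_i\gamma_i^pZ(a_i^p)$. Recall that $Z(\delta b)=b(\infty)$ for $b\in\cB_{ps}$. By Theorem \ref{thm: decomposition} and Proposition \ref{prop: values}, we can write $\xi^p=\xi'+\gamma\omega^{-ps}$, where $\xi'$ is a combination of values of admissible letters and $\gamma\omega^{-ps}\in\zeta\Kb[\zeta]$. Since $\varphi^p=0$, we get $\xi'=0$. Then $\xi=\gamma^{1/p}\omega^{-s}$, contrary to Theorem \ref{thm: independence}.
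\end{proof}

Borel's theorem \cite[Theorem 7.11]{MM65} states that a connected graded commutative Hopf algebra of finite type over a perfect field is, as an algebra, a tensor product of algebras with one homogeneous generator. We apply it to $\cH$ with doubled degrees. Being reduced, $\cH$ is a polynomial algebra on homogeneous generators.

Homogeneous lifts of these generators, together with $\zeta$, generate $\Zb$. Since $\zeta$ is not a zero divisor, the Hilbert series of $\Zb$ is that of $\cH$ divided by $1-X^{q-1}$. This is also the Hilbert series of the polynomial algebra on these elements, so they are algebraically independent. Theorem \ref{thm: A} gives their number in each weight. Those of weight at most $w$ generate the same algebra as the MZV's of weight at most $w$. This proves Part (3). \qed

\end{document}
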